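\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Lop}{\mathcal L}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cmax}{\widehat c}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{Existence and Classification of Traveling Waves for Reaction--Diffusion Equations in Stationary Ergodic Media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study traveling waves of $u_t=u_{xx}+f(x,u,\omega)$ in a stationary ergodic medium, with no mixing assumption and no bound on the width of the front. For an arbitrary reaction under which the state $1$ invades, we prove that the Heaviside solution converges in probability to a finite stack of random traveling waves. A wave from $0$ to $1$ exists exactly when this stack has one step. In the bistable case this wave is unique and almost surely attracts every front-like solution. In the monostable case, without the KPP condition, the admissible speeds form the interval from the spreading speed $c^*$ to $\max\{c^*,\lambda_1/\mu(\lambda_1)\}$, finite endpoints included, and each speed carries exactly one wave. Here $\lambda_1$ is the top of the spectrum of the linearization at $0$ and $\mu$ is its Lyapunov exponent. As applications, we treat slowly varying bistable media and give a monostable equation in a Poisson medium that has only one traveling wave.
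\end{abstract}

\section{Introduction}

\subsection{Background and the main questions}

Let $f$ be stationary and ergodic in $x$, with $f(x,0,\omega)=f(x,1,\omega)=0$, and consider
\begin{equation}\label{eq:main}
 u_t=u_{xx}+f(x,u,\omega),\qquad x\in\R,\quad 0\le u\le1.
\end{equation}
We ask when \eqref{eq:main} has a traveling wave, which speeds occur, and whether the speed determines the wave.

The periodic theory is well developed. Monostable equations have pulsating fronts at all speeds in a half-line $[c^*,\infty)$ \cite{BH02}, and these are unique in the KPP case \cite{HR11}. Bistable fronts exist when the intermediate periodic states are unstable \cite{FZ15,DHZ17}. For a general reaction, Ducrot, Giletti and Matano \cite{DGM14} showed that the Heaviside solution splits into finitely many pulsating fronts, provided that some compactly supported datum invades.

For random media, where fronts were surveyed by Xin \cite{Xin00}, the notion of wave is due to Matano \cite{Mat03} and Shen \cite{Shen04}: the profile must be a function of the medium seen from the front. Nolen and Ryzhik \cite{NR09} constructed such waves for ignition reactions. The main route to existence has been to construct a transition front in the sense of \cite{BH12}, that is, an entire solution of uniformly bounded width. This was done for ignition reactions in \cite{NR09,MRS10,Zla13}, for bistable reactions under a quantitative condition in \cite{NR09,Zla17}, and for KPP reactions under spectral conditions in \cite{Zla12,NRo17}. The route is not always available. Transition fronts may fail to exist \cite{NRRZ12,Zla17}, and in some random KPP media even the Heaviside solution has unbounded width \cite{CDS23}.

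Nadin \cite{Nad15} avoided bounds on the width by introducing critical traveling waves, the steepest entire solutions, which exist in every medium. He studied their speeds and attractivity in the monostable case, and we claim no novelty for the existence of the critical wave in that case. For a general reaction, however, a critical wave may be a steady state or may connect unknown intermediate states. To our knowledge, the existence of random traveling waves has remained open for general reactions, including general bistable ones.

We answer this question under a uniform version of the invasion hypothesis of \cite{DGM14}. The steepest entire solutions form finitely many random traveling waves with positive speeds, and this gives a necessary and sufficient condition for the existence of a wave from $0$ to $1$. In the bistable case we also prove uniqueness and almost sure global stability.

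\subsection{Admissible speeds of monostable waves}

Our second question is the ergodic counterpart of the half-line $[c^*,\infty)$. For KPP equations in almost periodic media, Nadin and Rossi \cite{NRo17} constructed transition fronts with speeds from the minimal one up to a threshold $\cmax$, when this range is nonempty. Liang, Xu, Zhou and Zhou \cite{LXZZ26} proved that no transition front of such an equation, with logistic reaction, is faster than $\cmax$.

We classify the waves for every nondegenerate monostable reaction and every ergodic medium. The set of speeds is
\[
 \{c^*\}\cup\{c<\infty:\ c^*<c\le\cmax\},
\]
with one wave for each speed. This covers pushed and pulled fronts and both endpoints. Without the KPP condition $c^*$ can exceed $\cmax$, and then the monostable equation has a single wave, as a bistable one does.

\subsection{Outline of the proof}

The steepest entire solutions are totally ordered and fill the strip $\R\times[0,1]$ \cite{DGM14,Nad15}. The main task is to show that only finitely many of them are steady. Above a linearly stable steady state, we compare the Heaviside solution with a slow exponential barrier. Since the solution invades, it breaks through the barrier at a set of points of positive density, each time with an amplitude bounded below. This forces a gap of definite size above the steady state. A Laplace transform in time then gives each gap a Lipschitz passage time, and so a speed.

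For uniqueness we use the sub- and supersolutions of Fife and McLeod \cite{FM77} and a squeezing argument in the manner of Chen \cite{Chen97}. A subexponential lower bound on the time derivative takes the place of a bound on the width. In the monostable case we locate the abscissa of convergence of the Laplace transform, as in \cite{DK78,CC04}, and then identify the leading edge with a positive solution of the linearized equation. Two techniques come from \cite[Lemma~7.3 and Proposition~6.1]{LXZZ26}: the selection of records of positive density, and the passage to a linear solution by Duhamel's formula from $t=-\infty$.

Section~\ref{sec:setting} contains the statements and Section~\ref{sec:prelim} the basic estimates. Existence is proved in Sections~\ref{sec:steep} and~\ref{sec:exist}, the bistable result in Section~\ref{sec:stab}, and the monostable result in Sections~\ref{sec:edge} and~\ref{sec:mono}. Sections~\ref{sec:appl} and~\ref{sec:remarks} give examples and remaining questions.

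\section{Assumptions and main results}\label{sec:setting}

\subsection{The medium and the linearized operators}

Let $(\tau_y)_{y\in\R}$ be a measurable, measure-preserving, ergodic flow on a probability space $(\Omega,\PP)$. Let $f$ be measurable, with $f(x+y,u,\omega)=f(x,u,\tau_y\omega)$. Solutions of \eqref{eq:main} always take values in $[0,1]$. We assume throughout:
\begin{itemize}
\item[(H1)] $f(x,0,\omega)=f(x,1,\omega)=0$, and $f$ and $f_u$ are $K$-Lipschitz in $(x,u)$, where $K\ge1$ is deterministic.
\item[(H2)] There is a continuous, compactly supported function $0\le\zeta<1$ such that the solution with initial datum $\zeta$ tends to $1$ as $t\to+\infty$, locally uniformly in $x$ and uniformly in $\omega$.
\end{itemize}
By comparison, (H2) holds if $f\ge f_0(u)$ for a homogeneous monostable, ignition or bistable reaction with $\int_0^1f_0>0$ \cite{AW78,FM77}.

We usually omit $\omega$. Almost sure statements hold on invariant sets of full measure. Constants $C$ and terms $o(\cdot)$ may depend on $\omega$ unless they are called deterministic.

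An \emph{invariant steady state} is a measurable family of steady states with $p(x+y,\omega)=p(x,\tau_y\omega)$. For such $p$, put
\[
 \Lop_p=\partial_{xx}+f_u(x,p(x)),\qquad \lambda_1(p)=\sup\sigma(\Lop_p),
\]
where $\Lop_p$ acts on $L^2(\R)$. The number $\lambda_1(p)$ is deterministic. It is the increasing limit of the principal Dirichlet eigenvalues on $(-R,R)$. For $E>\lambda_1(p)$, let $\phi_E$ be the positive solution of $\Lop_p\phi=E\phi$ that is square integrable at $+\infty$, with $\phi_E(0)=1$. Let $\phi_{\lambda_1(p)}$ be the limit as $E\downarrow\lambda_1(p)$. Lemma~\ref{lem:linear} shows that
\[
 \mu(E)=-\lim_{x\to\pm\infty}x^{-1}\log\phi_E(x)
\]
exists, is deterministic, and equals the Lyapunov exponent at $E$.

\subsection{Traveling waves}

\begin{definition}\label{def:wave}
Let $p<q$ be invariant steady states. A \emph{traveling wave} from $p$ to $q$ with speed $c\in(0,\infty)$ is a measurable family of entire solutions $p<U<q$ for which there is a measurable function $T(y,\omega)$ such that, almost surely,
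\begin{equation}\label{eq:cocycle}
 U(t,x,\tau_y\omega)=U(t+T(y,\omega),x+y,\omega),\qquad
 \lim_{y\to\pm\infty}\frac{T(y,\omega)}y=\frac1c,
\end{equation}
and $U(t,\cdot)$ tends locally uniformly to $p$ as $t\to-\infty$ and to $q$ as $t\to+\infty$. The wave is \emph{increasing} if $U_t>0$. Waves that differ by an $\omega$-dependent time shift are identified.
\end{definition}

Suppose that the passage time $T$ is continuous in $y$, and let $X(t)=\max\{y:T(y)=t\}$. Then
\[
 U(t,x,\omega)=U\bigl(0,x-X(t),\tau_{X(t)}\omega\bigr).
\]
If also $U(0,-\infty)=1$ and $U(0,+\infty)=0$, then $U$ is a random traveling wave in Shen's sense \cite{Shen04,NR09}. All the waves from $0$ to $1$ that we construct have these properties. No monotonicity is assumed in our uniqueness statements.

Let $u^y$ denote the solution with initial datum $\mathbf 1_{(-\infty,y]}$.

\begin{theorem}\label{thm:terrace}
There are a deterministic integer $n\ge1$, invariant steady states $0=p_0<p_1<\dots<p_n=1$, and increasing traveling waves $U_k$ from $p_{k-1}$ to $p_k$, with Lipschitz passage times, such that the following hold.
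\begin{enumerate}
\item[(i)] $\lambda_1(p_k)\le0$ for $1\le k\le n$.
\item[(ii)] For $x>0$, let $t_k(x)$ and $s_k(x)$ be the first times at which $u^0(\cdot,x)$ and $U_k(\cdot,x)$ equal $\frac12(p_{k-1}+p_k)(x)$. For every $L>0$,
\[
 \sup_{|t|,|z|\le L}\bigl|u^0(t_k(x)+t,x+z)-U_k(s_k(x)+t,x+z)\bigr|\longrightarrow0
\]
in probability as $x\to+\infty$.
\item[(iii)] A traveling wave from $0$ to $1$ exists if and only if $n=1$. In particular, one exists if every invariant steady state $0<p<1$ has $\lambda_1(p)>0$.
\end{enumerate}
\end{theorem}

When $n=1$ we write $U^*=U_1$ and denote its speed by $c^*$.

\begin{theorem}\label{thm:single}
Suppose $n=1$. Then $U^*(t,-\infty)=1$, $U^*(t,+\infty)=0$, and
\[
 \|u^0(t_1(x),\cdot)-U^*(s_1(x),\cdot)\|_{L^\infty(\R)}\longrightarrow0
 \quad\text{in probability as }x\to+\infty.
\]
Moreover, almost surely and for every $\eps>0$, as $t\to+\infty$, $u^0(t,x)$ tends to $1$ uniformly for $x\le(c^*-\eps)t$ and to $0$ uniformly for $x\ge(c^*+\eps)t$.
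\end{theorem}

\subsection{Bistable and monostable reactions}

We consider two classes of reactions, each defined by a deterministic constant $\nu>0$:
\begin{itemize}
\item[(B)] $f_u(x,0,\omega)\le-\nu$ and $f_u(x,1,\omega)\le-\nu$;
\item[(M)] $f(x,u,\omega)\ge\nu u(1-u)$.
\end{itemize}

\begin{theorem}\label{thm:bistable}
Assume \textup{(B)} and $n=1$. Then $U^*$ is the only traveling wave from $0$ to $1$. Almost surely, for every solution $u$ with $u(0,-\infty)=1$ and $u(0,+\infty)=0$, there is $\sigma\in\R$ such that
\[
 \lim_{t\to+\infty}\|u(t,\cdot)-U^*(t+\sigma,\cdot)\|_{L^\infty(\R)}=0.
\]
\end{theorem}

Under (M), hypothesis (H2) holds automatically. Steady states are concave, hence equal to $0$ or $1$, so $n=1$. In this case $\lambda_1$, $\phi_E$ and $\mu$ refer to $p=0$. We have $\lambda_1\ge\nu$, and we set
\[
 \cmax=\frac{\lambda_1}{\mu(\lambda_1)}\in(0,+\infty].
\]

\begin{theorem}\label{thm:mono}
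Assume \textup{(M)} and let $0<c<\infty$. A traveling wave from $0$ to $1$ with speed $c$ exists if and only if
\[
 c^*\le c\le\max\{c^*,\cmax\}.
\]
For each such $c$ the wave is unique and increasing. If $c>c^*$, then after a time shift
\[
 U(t,x)\sim e^{Et}\phi_E(x)\qquad\text{as }x\to+\infty,
\]
where $E$ is the smallest root of $E=c\mu(E)$ in $[\lambda_1,\infty)$.
\end{theorem}

\section{Estimates for the linearized and nonlinear equations}\label{sec:prelim}

We begin with the spectral facts. The inequality in (i) is of Deift--Simon type \cite{DS83}.

\begin{lemma}\label{lem:linear}
Fix an invariant steady state $p$. Write $a=f_u(x,p(x))$, $\Lop=\Lop_p$ and $\lambda_1=\lambda_1(p)$. Almost surely, the following hold for all $E\ge\lambda_1$.
\begin{enumerate}
\item[(i)] The function $m_E=-\phi_E'/\phi_E$ is stationary, $|m_E|\le\sqrt{E+K}$, and $\mu(E)=\EE\,m_E(0)$. The function $\mu$ is continuous, concave and strictly increasing, and $\mu(E)\ge\sqrt{E-\lambda_1}$.
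\item[(ii)] Let $E>\lambda_1$, and let $G_E$ be the integral operator $(E-\Lop)^{-1}$. If $0\le g(x)\le e^{-\gamma x+o(|x|)}$ with $0\le\gamma<\mu(E)$, then $G_Eg(x)\le e^{-\gamma x+o(|x|)}$.
\item[(iii)] For $z\in\mathbb C$, let $S_z$ solve $\Lop S=zS$, $S(0)=0$, $S'(0)=1$. For every $\eps>0$ we have $|S_z(x)|+|S_z'(x)|\le Ce^{(\mu(E)+\eps)x}$ for $x\ge0$, uniformly for $z$ in a disc centered at $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
The function $m_E$ solves $m'=m^2-(E-a)$ on all of $\R$. This gives the bound, since otherwise $m$ would blow up in one direction. For $E>\lambda_1$,
\[
 m_E(0)=\min\Bigl\{\int_0^\infty\psi'^2+(E-a)\psi^2:\ \psi\in H^1(0,\infty),\ \psi(0)=1\Bigr\},
\]
which is concave and increasing in $E$. Hence $m_{\lambda_1}$ exists as a monotone limit. The ergodic theorem gives $\mu(E)=\EE\,m_E(0)\ge0$, simultaneously for all $E$ by monotonicity and continuity.

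For $E>\lambda_1$, the bounded function $g=m_E-m_{\lambda_1}\ge0$ satisfies
\[
 g'=g\,(m_E+m_{\lambda_1})-(E-\lambda_1).
\]
It is bounded away from zero, since otherwise it would become negative. Dividing by $g$ and averaging,
\[
 \mu(E)+\mu(\lambda_1)=(E-\lambda_1)\,\EE\frac1{g(0)}\ge\frac{E-\lambda_1}{\mu(E)-\mu(\lambda_1)}.
\]
This proves (i).

The kernel of $G_E$ is symmetric and bounded on the diagonal. For $x\ge x'$ it equals $G_E(x',x')\phi_E(x)/\phi_E(x')$. It is therefore at most $\exp(-\mu(E)|x-x'|+o(|x|)+o(|x'|))$, and (ii) follows.

For (iii), let $\Phi_z(\ell)$ be the transfer matrix on $[0,\ell]$. Since $S_E(x)=\phi_E(x)\int_0^x\phi_E^{-2}$, we have $\ell^{-1}\log\|\Phi_E(\ell)\|\to\mu(E)$ boundedly. Choose $\ell$, and then a disc $D$ around $E$, so that $F=\ell^{-1}\sup_{z\in D}\log\|\Phi_z(\ell)\|$ has mean less than $\mu(E)+\eps$. Cut $[0,x]$ into blocks of length $\ell$ and average over the position of the first cut. This gives $\log\|\Phi_z(x)\|\le C+\int_0^xF(\tau_y\omega)\,dy$ on $D$, and the ergodic theorem applies.
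\end{proof}

Let $w\ge0$ be a bounded solution of $w_t=w_{xx}+b(t,x)w$, with $|b|\le K$, defined from time $t-1$ on. Comparison with the heat kernel from that time gives the Harnack inequality
\begin{equation}\label{eq:harnack}
 w(t+s,x)\ge e^{-K(s+2)}(s+1)^{-1/2}e^{-|x-x'|^2/(4s)}\,w(t,x'),\qquad s>0.
\end{equation}
It applies to the difference of two ordered solutions of \eqref{eq:main}, and to $U_t$ for an increasing wave $U$.

\begin{lemma}\label{lem:invasion}
There are deterministic constants $\theta_1<1$, $c_0>0$ and $C_\theta$, for $\theta<1$, with the following property. If a solution defined from time $t-2$ on satisfies $u(t,x)\ge\theta_1$, then
\[
 u(t',x')\ge\theta\qquad\text{for }t'\ge t+C_\theta+|x'-x|/(2c_0).
\]
Moreover, $u^0(t,x)\to1$ uniformly for $x\le c_0t$.
\end{lemma}
\begin{proof}
By (H2) there is $t_0$ such that the solution starting from $\zeta$ lies above $\zeta(\cdot-y)$ for $|y|\le1$ and $t\ge t_0$. By iteration it does so for every $y$ when $t\ge t_0(|y|+1)$. If $\theta_1$ is close to $1$, then \eqref{eq:harnack} for $1-u$ gives $u(t-1,\cdot)\ge\zeta(\cdot-x)$. Both assertions follow with $c_0=1/(2t_0)$.
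\end{proof}

The next lemma is a version of \cite[Lemma~3.2]{LXZZ26} for a fixed realization.

\begin{lemma}\label{lem:growth}
Let $0<b<\lambda_1(p)$. Almost surely there are $\theta_0,C>0$ with the following property. Suppose $u$ is a solution defined from time $t_0-1$ on, $u-p$ has one sign, and $w=|u-p|$ satisfies $w(t,0)\le\theta_0$ on $[t_0,t_1]$. Then $w(t,0)\le Ce^{b(t-t_1)}$ on $[t_0,t_1]$.
\end{lemma}
\begin{proof}
Choose $I=(-R,R)$ with principal Dirichlet eigenvalue $\lambda_I>b$. For small $\theta_0$, \eqref{eq:harnack} gives $Kw\le\lambda_I-b$ on $[t_0,t_1-1]\times I$. There $w_t\ge(\Lop_p-\lambda_I+b)w$. For $t_0\le t\le t_1-2$ we also have $w(t+1,\cdot)\ge C^{-1}w(t,0)$ on $I$. Comparison with the principal eigenfunction yields $\theta_0\ge C^{-1}e^{b(t_1-t)}w(t,0)$.
\end{proof}

For an entire solution $V>p$ and $b>0$, define
\[
 N_b(x)=\int_\R e^{-bt}\bigl(V(t,x)-p(x)\bigr)\,dt.
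\]

\begin{lemma}\label{lem:laplace}
If $N_b(0)<\infty$, then $N_b$ is finite everywhere, and
\[
 |N_b'|\le\sqrt{b+K}\,N_b,\qquad V(t,x)-p(x)\le Ce^{bt}N_b(x).
\]
If moreover $V$ is a traveling wave with speed $c$, then $N_b(x)=e^{-bx/c+o(|x|)}$.
\end{lemma}
\begin{proof}
Finiteness and the second inequality follow from \eqref{eq:harnack}. Integrating the equation gives
\begin{equation}\label{eq:Node}
 N_b''=bN_b-\int_\R e^{-bt}\bigl(f(x,V)-f(x,p)\bigr)\,dt.
\end{equation}
So $|N_b''|\le(b+K)N_b$, and the Riccati argument of Lemma~\ref{lem:linear} bounds $N_b'/N_b$. For a wave, $N_b'/N_b$ is stationary, so $x^{-1}\log N_b(x)$ converges almost surely. The identity $N_b(x,\omega)=e^{-bT(x)}N_b(0,\tau_x\omega)$ shows that the limit in probability is $-b/c$.
\end{proof}

We call a wave $V$ from $0$ to $1$ with speed $c$ \emph{localized} if, almost surely, for all $\delta,\eps>0$ there is $C$ such that
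\begin{equation}\label{eq:localized}
 V(t,x)\le\delta\ \text{ for }t\le\frac xc-\eps|x|-C,\qquad
 V(t,x)\ge1-\delta\ \text{ for }t\ge\frac xc+\eps|x|+C.
\end{equation}
In particular, $V(t,-\infty)=1$ and $V(t,+\infty)=0$.

\begin{lemma}\label{lem:localized}
A wave $V$ from $0$ to $1$ is localized if $N_b(0)<\infty$ almost surely for some $b>0$. Under \textup{(B)} or \textup{(M)}, every wave from $0$ to $1$ is localized. If $U$ is increasing and localized, then for each $\delta>0$ the function
\[
 m(t)=\inf\{U_t(t,x):\ \delta\le U(t,x)\le1-\delta\}
\]
is locally bounded away from zero and satisfies $m(t)\ge e^{-o(|t|)}$ as $t\to\pm\infty$.
\end{lemma}
\begin{proof}
If $\PP(B)>0$, the ergodic theorem gives points $y$ with $\tau_y\omega\in B$ within distance $o(|x|)$ on each side of $x$. Take $B=\{V(t_1,0)\ge\theta_1\}$ with $t_1$ large. Then $V(t_1+T(y),y)\ge\theta_1$, and Lemma~\ref{lem:invasion} gives the second half of \eqref{eq:localized}.

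If $N_b(0)<\infty$, the first half follows from Lemma~\ref{lem:laplace}. Under (M) this applies to all $b<\lambda_1$, by Lemma~\ref{lem:growth}. Under (B), small constants $\delta$ are supersolutions. Take $B=\{V(t,0)\le\delta\text{ for all }t\le-t_1\}$, and points $y<x<y'$ as above. Since $V\to0$ on $[y,y']$ as $t\to-\infty$, comparison gives $V(t,x)\le\delta$ for $t\le\min\{T(y),T(y')\}-t_1$.

Finally, let $\delta\le U(t,x)\le1-\delta$. By \eqref{eq:localized}, $x=ct+o(|t|)$, and $U(t-s,x)\le\delta/2$ for some $s=o(|t|)$. Hence $U_t(t',x)\ge\delta/(2s)$ for some $t'\in(t-s,t)$. Apply \eqref{eq:harnack} to $U_t$. For bounded $t$ the set in the definition of $m$ is bounded, which gives the local bound.
\end{proof}

\section{The steepest entire solutions}\label{sec:steep}

We say that $v$ is \emph{steeper} than $w$ if there are no points $x<x'$ with $v(x)<w(x)$ and $v(x')>w(x')$. This relation passes to pointwise limits. By the zero number principle, $u^y(t,\cdot)$ is steeper than $v(t,\cdot)$ for every solution $v$ and every $t>0$; see \cite{Ang88} and \cite[Section~2.1]{DGM14}.

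Let $\Zs(\omega)$ be the set of entire solutions $Z$ such that $Z(t,\cdot)$ is steeper than $v(t',\cdot)$ for all entire solutions $v$ and all $t,t'$. This set contains $0$ and $1$, is compact for locally uniform convergence, and is invariant under time shifts. The elements of $\Zs(\tau_y\omega)$ are the spatial translates of those of $\Zs(\omega)$. The following lemma is essentially contained in \cite{DGM14,Nad15}.

\begin{lemma}\label{lem:foliation}
For each $\theta\in[0,1]$ there is exactly one $Z^\theta\in\Zs$ with $Z^\theta(0,0)=\theta$. It is continuous and strictly increasing in $\theta$, measurable in $\omega$, and either steady or increasing in time. If $0<\theta<1$ and $t^y(\theta)$ is the first time at which $u^y(t,0)=\theta$, then
\begin{equation}\label{eq:pullback}
 u^y(t^y(\theta)+\cdot,\cdot)\longrightarrow Z^\theta\quad\text{locally uniformly as }y\to-\infty.
\end{equation}
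Moreover, for every $L$ and $\omega$,
\[
 e_L(t,\omega):=\sup_{y\in\R,\ t'\ge t}\ \min_{Z\in\Zs(\omega)}\ \max_{|s|,|x|\le L}|u^y(t'+s,x)-Z(s,x)|\longrightarrow0
 \quad\text{as }t\to+\infty.
\]
\end{lemma}
\begin{proof}
If $t_j\to+\infty$, every limit of $u^{y_j}(t_j+\cdot,\cdot)$ belongs to $\Zs$, whatever the points $y_j$. By parabolic compactness, $e_L(t)\to0$. The time $t^y(\theta)$ is finite by (H2). It tends to infinity as $y\to-\infty$, because
\begin{equation}\label{eq:expbound}
 u^y(t,x)\le e^{(K+\gamma^2)t-\gamma(x-y)},\qquad\gamma>0.
\end{equation}
Hence $Z^\theta$ exists.

Two elements of $\Zs$ are each steeper than the other, so at each time their difference has one sign. By the strong maximum principle they are strictly ordered or identical. This gives uniqueness, \eqref{eq:pullback}, and the dependence on $\theta$ and $\omega$. Time shifts act on $\Zs\simeq[0,1]$ as a flow, so each orbit is constant or strictly monotone. Since $Z^\theta(t,0)\le\theta$ for $t\le0$, it cannot decrease.
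\end{proof}

Let $p<1$ be an invariant steady state that belongs to $\Zs$. Let $p^+$ be the infimum of the steady elements of $\Zs$ lying strictly above $p$. It is again an invariant steady state in $\Zs$. If $p^+>p$, the elements of $\Zs$ strictly between them are the time shifts of one increasing solution, with limits $p$ and $p^+$. The next proposition is the main step in the existence proof.

\begin{proposition}\label{prop:gap}
There are $E,\eta_0>0$, depending only on $K$ and $c_0$, with the following property. If $\lambda_1(p)\le0$, then $p^+>p$ almost surely and
\[
 \EE\bigl[p^+(0)-p(0)\bigr]\ge\eta_0.
\]
Moreover, every $Z\in\Zs$ strictly between $p$ and $p^+$ satisfies
\begin{equation}\label{eq:backward}
 Z(t,x)-p(x)\le Ce^{2Et}\phi_E(x),\qquad t\le0,\quad x\in\R.
\end{equation}
\end{proposition}
\begin{proof}
Put $E=\min\{1,c_0^2/25\}$, $\eta=E/K$, $\phi=\phi_E$ and $\ell=-\log\phi$. By Lemma~\ref{lem:linear}, $\ell$ is Lipschitz with constant $M=\sqrt{K+1}$, and $\ell(x)/x\to\mu(E)\ge\sqrt E$. Let $w=u^0-p$ and
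\[
 R(t)=\sup_{x\in\R}\frac{w_+(t,x)}{e^{2Et}\phi(x)}.
\]
By \eqref{eq:expbound}, the quotient tends to zero as $x\to\pm\infty$, locally uniformly in $t\ge0$. So $R$ is locally bounded, and for $t>0$ it is continuous and the supremum is attained. By the ergodic theorem, $1-p$ is bounded below at some points $x=c_0t-o(t)$. Lemma~\ref{lem:invasion} then gives
\begin{equation}\label{eq:Rgrowth}
 \liminf_{t\to+\infty}t^{-1}\log R(t)\ge c_0\sqrt E-2E\ge3E.
\end{equation}

For large $r$, let $t_r$ be the first time at which $R=e^r$, and let $x_r$ be a point where the supremum is then attained. We have $t_r\to\infty$, and $2Et_r\le r$ for large $r$ by \eqref{eq:Rgrowth}. The function $e^{r+2Et}\phi$ lies above $w$ up to time $t_r$ and touches it at $(t_r,x_r)$. At that point, with $a=f_u(x,p)$,
\[
 2Ew\le w_t=w_{xx}+f(x,p+w)-f(x,p)\le(E-a)w+aw+Kw^2.
\]
Hence $\eta\le w(t_r,x_r)\le1$. It follows that
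\begin{gather}
 r+2Et_r\le\ell(x_r)\le r+2Et_r+\log(1/\eta),\label{eq:position}\\
 w(t_r+s,x)\le e^{2Es}\phi(x)/\phi(x_r),\qquad -t_r\le s\le0,\quad x\in\R.\label{eq:record}
\end{gather}
Take $r=j\Delta$ with $\Delta=M+\log(1/\eta)$ and $j$ a large integer. By \eqref{eq:position}, the points $x_{j\Delta}$ are at least one unit apart and tend to $+\infty$. They also satisfy $x_{j\Delta}\le3j\Delta/\sqrt E$ for large $j$. So the union $Y$ of the unit intervals centered at them has lower density at least $d=\sqrt E/(3\Delta)$ in $(0,\infty)$.

For $L\ge1$, let $A_L$ be the event that there are $Z\in\Zs$ and $|z|\le1$ with
\[
 Z(0,z)\ge p(z)+\eta-\frac1L,\qquad
 Z(s,x)\le p(x)+e^{2Es}\frac{\phi(x)}{\phi(z)}+\frac1L\quad\text{on }[-L,0]\times[-L,L].
\]
Fix $t>L$. If $y\in Y$ is large and $e_L(t,\tau_y\omega)\le1/L$, then $\tau_y\omega\in A_L$ by \eqref{eq:record}. The ergodic theorem gives
\[
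 d\le\PP(A_L)+\PP\bigl(e_L(t)>1/L\bigr).
\]
Letting $t\to\infty$, we obtain $\PP(A_L)\ge d$. The events $A_L$ decrease, so their intersection $A$ has probability at least $d$.

On $A$, compactness gives $Z\in\Zs$ and $|z|\le1$ such that $Z(0,z)\ge p(z)+\eta$ and \eqref{eq:backward} holds. Thus $Z$ increases from $p$ to $p^+$, and $p^+(z)-p(z)\ge\eta$. Steady states have a Lipschitz constant depending only on $K$. Integrating $p^+-p$ over $[-2,2]$ and using stationarity gives $\eta_0$.

By comparison, \eqref{eq:backward} implies
\begin{equation}\label{eq:forward}
 Z(t,x)-p(x)\le Ce^{(E+2K)t}\phi(x),\qquad t\ge0.
\end{equation}
So \eqref{eq:backward} persists under time shifts of $Z$, with a different constant. Almost every $\omega$ has a translate in $A$, and the conclusions hold almost surely.
\end{proof}

\section{Proof of the existence results}\label{sec:exist}

\begin{proof}[Proof of Theorem~\ref{thm:terrace}]
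\emph{The steady states.} Put $p_0=0$, and $p_k=p_{k-1}^+$ as long as $p_{k-1}<1$. If $\lambda_1(0)\le0$, then $p_1>0$ by Proposition~\ref{prop:gap}. If $\lambda_1(0)>0$, Lemma~\ref{lem:growth} excludes steady states with $0<p(0)\le\theta_0$, so again $p_1>0$.

Whenever $p_k>p_{k-1}$, an entire solution $Z$ increases to $p_k$. If $\lambda_1(p_k)$ were positive, Lemma~\ref{lem:growth} applied to $p_k-Z$, with $t_1\to\infty$, would give $Z=p_k$. So $\lambda_1(p_k)\le0$, and Proposition~\ref{prop:gap} applies at the next step. Each further step raises $\EE\,p_k(0)$ by at least $\eta_0$. The construction therefore reaches $p_n=1$ after finitely many steps. This proves (i).

\emph{The passage times.} Fix $k$, write $p=p_{k-1}$, and let $Z\in\Zs$ increase from $p$ to $p_k$. By \eqref{eq:backward} or Lemma~\ref{lem:growth}, the transform $N_b$ of $Z$ is finite for a deterministic $b>0$. We take $b=E$ if $\lambda_1(p)\le0$, and $b=\lambda_1(0)/2$ otherwise. Let $U_k$ be the time shift of $Z$ for which $N_b(0)=1$. This normalization gives the identity in \eqref{eq:cocycle} with
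\[
 T(y)=-b^{-1}\log N_b(y).
\]
By Lemma~\ref{lem:laplace}, $T'$ is bounded and stationary. Hence $T(y)/y\to\kappa:=\EE\,T(1)$ as $y\to\pm\infty$. It remains to show that $\kappa>0$.

Suppose $\lambda_1(p)\le0$. Combine \eqref{eq:backward} and \eqref{eq:forward} with $\min\{1,v\}\le v^\alpha$, where $\alpha>0$ and $\alpha(E+2K)<b$. This gives $N_b\le C(\phi_E+\phi_E^\alpha)$, so $\kappa>0$.

Otherwise $p=0$ and $\lambda_1(0)>0$. Put $N^y(x)=\int_1^\infty e^{-bt}u^y(t,x)\,dt$. By \eqref{eq:harnack}, $\log(N^y(0)/N^y(1))$ has a deterministic bound. Apply Lemma~\ref{lem:growth} with an exponent $b'>b$, and then \eqref{eq:harnack}. For $x=0,1$ we get $u^y(t^y(\theta_0)+t,x)\le C\min\{1,e^{b't}\}$ whenever $t^y(\theta_0)+t\ge1$. By \eqref{eq:pullback} and dominated convergence, $N^y(0)/N^y(1)\to e^{bT(1)}$ as $y\to-\infty$. Stationarity now gives
\[
 \EE\log\frac{N^0(j)}{N^0(j+1)}\longrightarrow b\kappa,\qquad\text{and so}\qquad
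 -\frac1j\,\EE\log N^0(j)\longrightarrow b\kappa.
\]
On the other hand, \eqref{eq:expbound} gives $N^0(j)\le Ce^{-\alpha j}$ with deterministic $C$, if $0<\alpha<1$ and $\alpha(K+1)<b$. So $\kappa>0$.

\emph{Convergence.} Translate by $x$. The quantity in (ii) then has the law of the distance on $[-L,L]^2$ between $u^{-x}(t^{-x}(\theta)+\cdot,\cdot)$ and $Z^\theta$, where $\theta=\frac12(p_{k-1}+p_k)(0)$. This tends to zero by \eqref{eq:pullback}.

\emph{The criterion.} If $n=1$, then $U_1$ is a wave from $0$ to $1$. Suppose that $n\ge2$ and that $V$ is such a wave. For large $t_1$, with positive probability, $V(t,0)>p_1(0)$ for all $t\ge t_1$ and $V(t,0)<p_1(0)$ for all $t\le-t_1$. Since $V(0,y,\omega)=V(-T(y),0,\tau_y\omega)$, ergodicity gives $y<0<y'$ with $V(0,y)>p_1(y)$ and $V(0,y')<p_1(y')$. This contradicts $p_1\in\Zs$. The last assertion of (iii) follows from (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
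The wave $U^*$ is localized by Lemma~\ref{lem:localized}, which gives its spatial limits. Put $v_y=u^y(t^y(1/2),\cdot)$ and $W=Z^{1/2}(0,\cdot)$. Compare $v_y$ with $Z^\theta(0,\cdot)$ by steepness, and let $\theta\to1/2$ from either side. We obtain $v_y\ge W$ on $(-\infty,0]$ and $v_y\le W$ on $[0,\infty)$. Hence the locally uniform convergence $v_y\to W$ is uniform on $\R$. Translating as above proves the first limit.

Now let $t_j$ and $s_j$ be the first times at which $u^0(\cdot,j)$ and $U^*(\cdot,j)$ equal $\theta_1$. By \eqref{eq:localized}, $s_j/j\to1/c^*$. We have $s_{j+1}-s_j=g(\tau_j\omega)$ and $t_{j+1}-t_j=g_j(\tau_j\omega)$, where $g=s_1-s_0$ and $g_j$ is the corresponding difference for $u^{-j}$. By Lemma~\ref{lem:invasion}, the $g_j$ have a deterministic bound for large $j$. By \eqref{eq:pullback}, $g_j\to g$ almost surely.

Maker's ergodic theorem \cite{Mak40} states that, for such a sequence, the averages of $(g_j-g)(\tau_j\omega)$ tend to zero almost surely. Thus $t_j/j\to1/c^*$, and Lemma~\ref{lem:invasion} gives the convergence to $1$.

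Finally, take $j=\lceil(c^*+\eps/2)t\rceil$ and $t'=(1+3\eps/(4c^*))t$. For large $t$ we have $u^0(t,j)<\theta_1<U^*(t',j)$. By steepness, $u^0(t,x)\le U^*(t',x)$ for $x\ge j$, and \eqref{eq:localized} gives the convergence to $0$.
\end{proof}

\section{Stability of increasing waves and proof of the bistable result}\label{sec:stab}

In this section we assume (B) or (M), and $U$ is an increasing wave from $0$ to $1$. Put $\beta=\nu/2$. Fix $\delta\in(0,1/4)$ such that $f_u\le-\beta$ for $u\ge1-2\delta$, and also for $u\le2\delta$ in case (B). In case (B) let $\chi\equiv1$. In case (M) let $\chi$ be smooth and nondecreasing, equal to $0$ on $[0,\delta]$ and to $1$ on $[1-\delta,1]$. For a solution $u$, define
\begin{align*}
 \sigma^+(u)&=\inf\{\sigma:\ \|(u(t,\cdot)-U(t+\sigma,\cdot))_+\|_\infty\to0\text{ as }t\to+\infty\},\\
 \sigma^-(u)&=\sup\{\sigma:\ \|(U(t+\sigma,\cdot)-u(t,\cdot))_+\|_\infty\to0\text{ as }t\to+\infty\}.
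\end{align*}
Since $U_t$ is bounded, these extrema are attained when finite.

\begin{lemma}\label{lem:FM}
There is a function $\Gamma(s,\omega)\ge\max\{1/\delta,2\|\chi'\|_\infty\}$, locally bounded in $s$, with $\Gamma(s,\tau_y\omega)=\Gamma(s+T(y),\omega)$, such that for $0<q\le1/\Gamma(s)$,
\begin{align*}
 u(t_0,\cdot)\le U(s,\cdot)+q\chi(U(s,\cdot))&\quad\Longrightarrow\quad\sigma^+(u)\le s-t_0+\Gamma(s)q,\\
 u(t_0,\cdot)\ge U(s,\cdot)-q\chi(U(s,\cdot))&\quad\Longrightarrow\quad\sigma^-(u)\ge s-t_0-\Gamma(s)q.
\end{align*}
\end{lemma}
\begin{proof}
Let $\widetilde m(t)=\min\{1,\inf_{|r|\le1}m(t+r)\}$, with $m$ from Lemma~\ref{lem:localized}. For a deterministic $C_0$ to be chosen, put
\[
 \xi(t)=2C_0\int_0^t\frac{e^{-\beta r}}{\widetilde m(s+r)}\,dr,\qquad
 \Gamma(s)=\max\{1/\delta,\ 2\|\chi'\|_\infty,\ \xi(+\infty)\}.
\]
The integral converges, locally uniformly in $s$, by Lemma~\ref{lem:localized}. Write $v=U(s+t+q\xi(t),x)$ and $\gamma=qe^{-\beta t}$, and note that $q\xi\le1$. Wherever $\overline u=v+\gamma\chi(v)$ is at most $1$,
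\[
 \overline u_t-\overline u_{xx}-f(x,\overline u)
 =(1+\gamma\chi')\bigl(f(x,v)+q\xi'U_t\bigr)-\beta\gamma\chi-\gamma\chi''v_x^2-f(x,v+\gamma\chi).
\]
Where $v\ge1-\delta$ or $v\le\delta$, this is nonnegative, because either $\chi=0$, or $\chi=1$ and $f_u\le-\beta$. Elsewhere it is at least $\frac12q\xi'U_t-C_0\gamma\ge0$, for a suitable $C_0$. So $\min\{1,\overline u\}$ is a supersolution for $t\ge0$, which proves the first implication. Replacing $q$ by $-q$ gives a subsolution in the same way.
\end{proof}

\begin{lemma}\label{lem:trap}
Let $u(0,-\infty)=1$. In case \textup{(B)} assume $u(0,+\infty)=0$. In case \textup{(M)} assume that $u(0,\cdot)$ is continuous and positive, and that $U(-1,x)\le u(0,x)\le U(1,x)$ for large $x$. Then $\sigma^+(u)<+\infty$ and $\sigma^-(u)>-\infty$, and both are finite.
\end{lemma}
\begin{proof}
By recurrence, $\Gamma(s)$ stays bounded along sequences $s=T(y)$ tending to $+\infty$ and to $-\infty$. Fix $q$ with $q\Gamma\le1$ along them. If $R$ is large, the first hypothesis of Lemma~\ref{lem:FM}, with $t_0=0$, holds on $x\ge R$ for all $s\ge1$. It holds on $x\le R$ once $s$ is so large that $U(s,\cdot)\ge1-q$ there.

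The second hypothesis holds on $x\le-R$, where $u(0,x)\ge1-q$, because $v-q\chi(v)\le1-q$ on $[0,1]$. It holds on $x\ge-R$ for very negative $s$, because $U(s,\cdot)\to0$ uniformly there. In case (M) we use here the positivity of $u(0,\cdot)$ on $[-R,R]$ and the assumption for $x\ge R$. Finally, $\sigma^-\le\sigma^+$, since $U_t(T(y),y)$ is a positive stationary process.
\end{proof}

\begin{lemma}\label{lem:identify}
Let $V$ be a traveling wave from $0$ to $1$. The events $\{\sigma^\pm(V)=+\infty\}$ and $\{\sigma^\pm(V)=-\infty\}$ are invariant. If $\sigma^+(V)$ is finite, then $V\le U(\cdot+\sigma^+(V),\cdot)$ almost surely. If $\sigma^-(V)$ is finite, then $V\ge U(\cdot+\sigma^-(V),\cdot)$ almost surely.
\end{lemma}
\begin{proof}
By \eqref{eq:cocycle}, $\sigma^\pm(\tau_y\omega)=\sigma^\pm(\omega)+T_V(y)-T_U(y)$. If $\sigma^+$ is finite, shift $V$ in time so that $\sigma^+=0$. Then $T_V=T_U$, and
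\[
 (V-U)_+(t,x,\tau_y\omega)=(V-U)_+(t+T_U(y),x+y,\omega)\longrightarrow0\quad\text{as }y\to+\infty.
\]
A stationary process that tends to zero vanishes. The case of $\sigma^-$ is the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bistable}]
Take $U=U^*$. By Lemma~\ref{lem:trap}, $\sigma^\pm=\sigma^\pm(u)$ are finite, and we must show that they are equal. Choose deterministic $C_1$ and then $R$ so that, with positive probability,
\[
 \sup_{|s|\le1}\Gamma(s)\le C_1,\qquad U_t(0,0)\ge\frac1{C_1},\qquad
 \sup_{|t|\le1,\ |x|\ge R}U_t\le\frac1{4C_1}.
\]
Choose $y_j\to+\infty$ with $\tau_{y_j}\omega$ in this event, and put $t_j=T(y_j)$. Along a subsequence, the translates of $u$ and $U$ by $(t_j,y_j)$ converge to entire solutions $\widetilde u$ and $\widetilde U$ of a common limiting equation, with
\[
 \widetilde U(t+\sigma^-,x)\le\widetilde u(t,x)\le\widetilde U(t+\sigma^+,x).
\]
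Each inequality is either strict everywhere or an identity.

Suppose the second is strict. For some $\eps\in(0,1)$ we then have $\widetilde u(-\sigma^+,\cdot)<\widetilde U(-\eps,\cdot)$ on $[-R,R]$. Outside this interval we use the bound on $U_t$ and the definition of $\sigma^+$. For large $j$,
\[
 u(t_j-\sigma^+,\cdot)\le U(t_j-\eps,\cdot)+\frac\eps{2C_1}\quad\text{on }\R.
\]
Lemma~\ref{lem:FM} gives $\sigma^+\le\sigma^+-\eps/2$, which is absurd. The first inequality is an identity for the same reason. Since $\widetilde U$ is nondecreasing and not constant in time, $\sigma^+=\sigma^-$.

Any wave $V$ from $0$ to $1$ is localized, so this applies to $u=V$. By Lemma~\ref{lem:identify}, $V$ is a time shift of $U^*$.
\end{proof}

\section{The leading edge of a monostable wave}\label{sec:edge}

From now on we assume (M), and we write $a=f_u(x,0)\ge\nu$, $\Lop=\Lop_0$ and $P_t=e^{t\Lop}$. For a wave $V$ from $0$ to $1$, let
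\[
 E_V=\sup\{E>0:\ N_E(0)<\infty\}.
\]
This number is invariant under translations, hence deterministic. We have $E_V\ge\lambda_1$ by Lemma~\ref{lem:growth}. It is finite, because Lemma~\ref{lem:laplace} gives $E/c\le\sqrt{E+K}$ for $E<E_V$. We write $E_*$ for $E_{U^*}$.

\begin{lemma}\label{lem:abscissa}
Every wave $V$ from $0$ to $1$ with speed $c$ satisfies
\[
 E_V\le c\mu(E_V),\qquad \frac{E_V}c\le\frac{E_*}{c^*}.
\]
\end{lemma}
\begin{proof}
Put $g=f(x,V)-aV$, so that $|g|\le KV^2$. The function $F_z(x)=\int_\R e^{-zt}g(t,x)\,dt$ is analytic for $0<\operatorname{Re}z<2E_V$. If $0<b_1\le\operatorname{Re}z\le b_2<2E_V$, Lemma~\ref{lem:laplace} gives
\[
 |F_z(x)|\le C\bigl(N_{b_1/2}(x)^2+N_{b_2/2}(x)^2\bigr)\le e^{-b_1x/c+o(x)}\qquad\text{as }x\to+\infty.
\]
For real $0<E<E_V$, equation \eqref{eq:Node} reads $(E-\Lop)N_E=F_E$.

Suppose $E_V>c\mu(E_V)$. For $E<E_V$ close to $E_V$, multiply this equation by $S_E$ and integrate over $(0,\infty)$. The boundary terms at infinity vanish by Lemmas~\ref{lem:linear}(iii) and~\ref{lem:laplace}, so
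\[
 N_E(0)=-\int_0^\infty S_E(x)F_E(x)\,dx.
\]
By the same bounds, the right side is analytic in a complex disc around $E_V$. But the abscissa of convergence of the Laplace transform of a nonnegative function is a singular point \cite[Chapter~II, Theorem~5b]{Wid41}. This contradiction proves the first inequality.

Let $0<\kappa<c^*/c$ and $x(t)=(c^*+c\kappa)t/2$. As $t\to-\infty$, localization gives $U^*(t,x(t))\to0$ and $V(\kappa t,x(t))\to1$. Since $x(t)<0$ and $U^*\in\Zs$, we obtain $U^*(t,0)\le V(\kappa t,0)$ for very negative $t$. Hence $E_*\ge\kappa E_V$, and we let $\kappa\uparrow c^*/c$.
\end{proof}

We use the following representation theorem. Every nonnegative entire solution of $H_t=\Lop H$ has the form
\begin{equation}\label{eq:widder}
 H(t,x)=\int e^{Et}\psi(x)\,d\varrho(E,\psi),
\end{equation}
where $\varrho$ is a nonnegative measure on the pairs with $E\ge\lambda_1$, $\psi>0$, $\Lop\psi=E\psi$ and $\psi(0)=1$. For $t<0$ this follows from Choquet's theorem and Pinchover's description of the minimal positive ancient solutions \cite{Pin88}; see also the proof of \cite[Lemma~5.1]{LXZZ26}. It extends to all $t$ by applying $P_t$.

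\begin{proposition}\label{prop:tail}
Let $V$ be a wave from $0$ to $1$ with speed $c>c^*$. Then $c\le\cmax$. If $E$ is the smallest root of $E=c\mu(E)$ in $[\lambda_1,\infty)$, there is a measurable $A(\omega)>0$ such that, for each $t$,
\[
 V(t,x)\sim Ae^{Et}\phi_E(x)\qquad\text{as }x\to+\infty.
\]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:linear}(i), the set $\{E\ge\lambda_1:E\le c\mu(E)\}$ is a compact interval $[E_-,E_+]$. It contains $E_V$ and $E_*$, and $E_*<c\mu(E_*)$. By concavity, $E<c\mu(E)$ in the interior. Also $E_+=c\mu(E_+)$ and $E_*<E_+$. Lemma~\ref{lem:abscissa} gives
\[
 \frac{E_V}c\le\frac{E_*}{c^*}\le\mu(E_*)<\mu(E_+)=\frac{E_+}c.
\]
We can therefore fix $E'$ with $E_V<E'<\min\{2E_V,E_+\}$. Then $E'>\lambda_1$ and $E'/c<\mu(E')$.

By Lemma~\ref{lem:laplace}, $g=f(x,V)-aV$ satisfies $|g(t,x)|\le Ce^{E't}N_{E'/2}(x)^2$. Since $G_{E'}=\int_0^\infty e^{-E's}P_s\,ds$, Lemma~\ref{lem:linear}(ii) shows that
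\begin{equation}\label{eq:remainder}
 J(t)=\int_{-\infty}^tP_{t-r}g(r)\,dr\qquad\text{satisfies}\qquad
 |J(t,x)|\le Ce^{E't}e^{-E'x/c+o(|x|)}.
\end{equation}
By Duhamel's formula,
\[
 H(t):=V(t)-J(t)=\lim_{r\to-\infty}P_{t-r}V(r)\ge0,
\]
and $H$ is an entire solution of $H_t=\Lop H$. It is not zero, since otherwise $V(t,0)\le Ce^{E't}$ and $E_V\ge E'$.

We now identify the measure in \eqref{eq:widder}. By \eqref{eq:remainder}, $H(x/c,x)\le e^{o(|x|)}$. Tonelli's theorem then shows that, for $\varrho$-almost every $(E,\psi)$,
\begin{equation}\label{eq:tonelli}
 \int_\R e^{-\eps|x|}e^{Ex/c}\psi(x)\,dx<\infty\qquad\text{for all }\eps>0.
\end{equation}
If $\psi\ne\phi_E$, their Wronskian is a nonzero constant. Both logarithmic derivatives are bounded, so $\psi\phi_E$ is bounded away from zero. Then $e^{Ex/c}\psi(x)$ grows exponentially at $+\infty$, contrary to \eqref{eq:tonelli}. So $\psi=\phi_E$, and \eqref{eq:tonelli} forces $E=c\mu(E)$. Thus $E\in\{E_-,E_+\}$. The bound $H(t,0)\le1+Ce^{E't}$, as $t\to+\infty$, excludes $E_+$.

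Consequently $E_-=c\mu(E_-)$ and $H=Ae^{E_-t}\phi_{E_-}$, with $A=\lim_{t\to-\infty}e^{-E_-t}V(t,0)>0$. If $c>\cmax$, then $E_-=\lambda_1<c\mu(\lambda_1)$, a contradiction. The asymptotic formula follows from \eqref{eq:remainder}, since $E'/c>\mu(E_-)$.
\end{proof}

\section{Proof of the monostable result}\label{sec:mono}

We first construct the faster waves. The subsolution is of the type used in \cite{NRo17}. Without the KPP condition the linear solution is not a supersolution, and we build one from $U^*$.

\begin{proposition}\label{prop:fast}
For every finite $c$ with $c^*<c\le\cmax$, there is an increasing traveling wave from $0$ to $1$ with speed $c$ and Lipschitz passage time.
\end{proposition}
\begin{proof}
We have $c\mu(\lambda_1)\le\lambda_1$ and $c\mu(E_*)>E_*$. So there is $E\in[\lambda_1,E_*)$ with $E=c\mu(E)$. Write $\phi=\phi_E$ and $h=e^{Et}\phi$.

Since $c^*\mu(E)<E$ and $c^*\mu(E_*)\ge E_*$, the chord of $\mu$ over $[E,E_*]$ has slope greater than $1/c^*$. Fix $0<\alpha<\min\{E,E_*-E\}$ and put $E_1=E+\alpha$. By concavity and continuity there is $\eps\in(0,\alpha)$ with
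\begin{equation}\label{eq:room}
 \mu(E_1-\eps)>\mu(E)+\alpha/c^*>\mu(E)+\alpha/c.
\end{equation}
Decrease the constant $\delta$ of Section~\ref{sec:stab}, within this proof, so that $3K\delta\le\eps$.

\emph{A subsolution.} Let $k=Me^{E_1t}G_{E_1}(\phi^{E_1/E})$. This is finite by \eqref{eq:room} and Lemma~\ref{lem:linear}(ii), and $k_t-\Lop k=Mh^{E_1/E}$. Since $a\ge0$, we have $G_{E_1}\ge(E_1-\partial_{xx})^{-1}$. As $\log\phi$ is Lipschitz, $k\ge C^{-1}Mh^{E_1/E}$ with $C$ deterministic.

Choose a deterministic $M\ge K$ so large that $h>k$ implies $h<\delta$. On $\{h>k\}$, the function $v=h-k$ satisfies
\[
 v_t-v_{xx}-f(x,v)\le-Mh^{E_1/E}+Kh^2\le0.
\]
So $(h-k)_+$ is a subsolution. Put $\underline u(t,x)=\sup_{s\le t}(h-k)_+(s,x)$, so that $0<\underline u\le\min\{\delta,h\}$.

The solution that equals $\underline u(-j,\cdot)$ at time $-j$ stays above $\underline u$. These solutions increase with $j$ to the smallest entire solution $U\ge\underline u$. By minimality, $U$ is nondecreasing in time. The functions $h$ and $k$ satisfy the identity in \eqref{eq:cocycle} with $T(y)=-E^{-1}\log\phi(y)$, and hence so does $U$. Moreover, $T(y)/y\to1/c$. As $t\to+\infty$, $U$ tends to a positive steady state, which must be $1$. It remains to prove that $U\to0$ as $t\to-\infty$.

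\emph{A supersolution.} Let $N_\alpha$ be the transform of $U^*$, and fix $0<\gamma<E-c^*\mu(E)$. For $t\le0$, put
\begin{gather*}
 v=U^*(t+e^{\gamma t/2},x),\qquad
 z=M'e^{E_1t}G_{E_1-\eps}\bigl(\phi N_\alpha+\phi^{E_1/E}\bigr),\\
 w=\min\{e^{\gamma t},h+z\},\qquad \overline u=\min\{1,v+w\}.
\end{gather*}
By \eqref{eq:room} and Lemma~\ref{lem:linear}(ii),
\[
 z\le Ce^{E_1t}e^{-\mu(E)x+o(|x|)}\bigl(e^{-\alpha x/c^*}+e^{-\alpha x/c}\bigr).
\]
Since $v\le Ce^{\alpha t}N_\alpha$, we can choose $M'$ so that, wherever $h\le1$,
\begin{equation}\label{eq:zsource}
 z_t-\Lop z=\eps z+M'h\bigl(e^{\alpha t}N_\alpha+h^{\alpha/E}\bigr)\ge\eps z+K(v+h)h.
\end{equation}
Where $v\le1-\delta$, localization gives $x\ge c^*t-o(|t|)$, and so $h+z\le e^{(E-c^*\mu(E))t+o(|t|)}$. Thus, for very negative $t$,
\begin{equation}\label{eq:branch}
 w=h+z<e^{\gamma t}\le\delta\qquad\text{wherever }v\le1-\delta.
\end{equation}

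On either branch of $w$, where $v+w\le1$, the residual of $v+w$ in \eqref{eq:main} is
\[
 \tfrac\gamma2e^{\gamma t/2}U^*_t+(w_t-w_{xx})-\bigl(f(x,v+w)-f(x,v)\bigr),
\]
and $w_t-w_{xx}\ge0$. We check its sign for very negative $t$ in three regions.
\begin{itemize}
\item Where $v\ge1-\delta$, it is nonnegative because $f$ decreases in $u$.
\item Where $\delta\le v\le1-\delta$, it is at least $e^{\gamma t/2-o(|t|)}-Ke^{\gamma t}\ge0$, by Lemma~\ref{lem:localized}.
\item Where $v\le\delta$, it is nonnegative by \eqref{eq:zsource}, since \eqref{eq:branch} gives
\[
 f(x,v+w)-f(x,v)\le aw+K(v+w)w\le aw+K(v+h)h+3K\delta z.
\]
\end{itemize}
So $\overline u$ is a supersolution on some interval $(-\infty,-t_0]$. There $\overline u\ge\min\{\delta,h\}\ge\underline u$, by \eqref{eq:branch}. Hence $U\le\overline u$ for $t\le-t_0$, and $U\to0$ locally uniformly as $t\to-\infty$. The strong maximum principle gives $U<1$ and $U_t>0$.
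\end{proof}

The last ingredient is a sliding lemma. As before, $\sigma^\pm$ are taken relative to an increasing wave $U$.

\begin{lemma}\label{lem:slide}
Let $V\not\equiv U$ be an entire solution and let $\eps_0>0$. If $V\le U$ and $V(0,x)\le U(-\eps_0,x)$ for large $x$, then $\sigma^+(V)<0$. If $V\ge U$ and $V(0,x)\ge U(\eps_0,x)$ for large $x$, then $\sigma^-(V)>0$.
\end{lemma}
\begin{proof}
We prove the first statement; the second is symmetric. Let $C_1=\sup_{|s|\le1}\Gamma(s)$. Choose $R$ so that the assumption holds for $x\ge R$, and so that $U\ge1-\delta$ and $U_t\le1/(2C_1)$ for $x\le-R$ and $|t|\le1$.

By the strong maximum principle, $V<U$. So for small $\eps>0$ we have $V(0,\cdot)\le U(-\eps,\cdot)$ on $x\ge-R$. On $x\le-R$ we have $V(0,\cdot)\le U(-\eps,\cdot)+\eps/(2C_1)$. Lemma~\ref{lem:FM} gives $\sigma^+(V)\le-\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
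Existence follows from Theorem~\ref{thm:terrace} and Proposition~\ref{prop:fast}. The upper bound on the speed and the asymptotic formula follow from Proposition~\ref{prop:tail}. Let $V$ be any wave from $0$ to $1$, with speed $c$.

\emph{The bound $c\ge c^*$.} Take $U=U^*$ and $q=1/\Gamma(0)$. For large $t_0$, localization gives $V(t_0,\cdot)\ge1-q$ on $x\le0$ and $V(t_0,0)>U^*(0,0)$. By steepness, $V(t_0,\cdot)\ge U^*(0,\cdot)$ on $x\ge0$. Hence $V(t_0,\cdot)\ge U^*(0,\cdot)-q\chi(U^*(0,\cdot))$ on $\R$, and Lemma~\ref{lem:FM} gives $\sigma^-(V)>-\infty$. Since both waves are localized, $c\ge c^*$.

\emph{Uniqueness for $c=c^*$.} We first exclude $\sigma^-(V)=+\infty$. Let $s_j$ and $r_j$ be the first times at which $U^*(\cdot,j)$ and $V(\cdot,j)$ equal $\theta_1$. The increments of $s_j-r_j$ form a stationary sequence, and $s_j-r_j=o(j)$ by localization. By Lemma~\ref{lem:invasion}, $U^*(s_j+C,j)\ge(1+\theta_1)/2$ for a fixed $C$. If $\sigma^-(V)=+\infty$, then for every $\sigma$ we get $V(s_j+C-\sigma,j)\ge\theta_1$ for large $j$. Hence $s_j-r_j\to+\infty$. This contradicts Kesten's theorem \cite{Kes75}: on the event that the partial sums of a stationary sequence tend to $+\infty$, they almost surely grow at least linearly.

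So $\sigma^-(V)$ is finite, and we shift $V$ to make it zero. By Lemma~\ref{lem:identify}, $V\ge U^*$. If $V\not\equiv U^*$, then $V(0,0)>U^*(\eps_0,0)$ for some $\eps_0>0$. By steepness, $V(0,x)\ge U^*(\eps_0,x)$ for $x\ge0$. Lemma~\ref{lem:slide} gives $\sigma^-(V)>0$, a contradiction. Thus $V=U^*$.

\emph{Uniqueness for $c>c^*$.} Let $U$ be the wave of Proposition~\ref{prop:fast}. Shift $U$ and $V$ in time so that both have $A=1$ in Proposition~\ref{prop:tail}. By Lemma~\ref{lem:trap}, $\sigma^\pm=\sigma^\pm(V)$ are finite. By Lemma~\ref{lem:identify},
\[
 U(t+\sigma^-,x)\le V(t,x)\le U(t+\sigma^+,x).
\]
Letting $x\to+\infty$ gives $\sigma^-\le0\le\sigma^+$.

If $\sigma^+>0$, then $\widetilde V=V(\cdot-\sigma^+,\cdot)$ satisfies $\widetilde V\le U$, and $\widetilde V(0,x)<U(-\sigma^+/2,x)$ for large $x$. Lemma~\ref{lem:slide} gives $\sigma^+(\widetilde V)<0$, whereas $\sigma^+(\widetilde V)=0$ by construction. So $\sigma^+=0$. In the same way $\sigma^-=0$, and $V=U$.
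\end{proof}

\section{Applications to random media}\label{sec:appl}

\subsection{Monostable reactions in a Poisson medium}

Let $\Pi$ be a Poisson process of unit intensity on $\R$. For $\eps>0$ and $\kappa\ge0$, put
\[
 f(x,u)=u(1-u)\bigl(a(x)+\kappa u\bigr),\qquad a(x)=1+\eps\min\{1,\operatorname{dist}(x,\Pi)\}.
\]
The function $a$ equals its maximum on arbitrarily long intervals, so $\lambda_1=1+\eps$. For $E>\lambda_1$ the function $\phi_E$ is convex, hence decreasing, and so $m_{\lambda_1}\ge0$. Averaging the Riccati equation gives
\[
 \EE\,m_{\lambda_1}(0)^2=\EE\bigl[\lambda_1-a(0)\bigr]\in(0,\eps).
\]
Therefore $0<\mu(\lambda_1)<\sqrt\eps$ and
\[
 \frac{1+\eps}{\sqrt\eps}<\cmax<\infty.
\]
Note that $\cmax$ does not depend on $\kappa$.

For $\kappa=0$, Theorem~\ref{thm:single} and comparison give $c^*\le2\sqrt{1+\eps}$. If $\eps\le1/3$, the admissible speeds thus form a bounded interval of positive length.

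For $\kappa\ge2$, comparison with the homogeneous reaction $u(1-u)(1+\kappa u)$ gives $c^*\ge\sqrt{\kappa/2}+\sqrt{2/\kappa}$ \cite{HR75}. So for every $\eps>0$ and all large $\kappa$, the equation has exactly one traveling wave from $0$ to $1$. In a periodic medium $\mu(\lambda_1)=0$, and Theorem~\ref{thm:mono} gives the usual half-line.

\subsection{Slowly varying bistable reactions}

Let $\vartheta(x,\omega)$ be stationary ergodic and $1$-Lipschitz, with values in $[\vartheta_0,\frac12-\vartheta_0]$ for some $\vartheta_0>0$. The reaction
\[
 f(x,u)=u(1-u)\bigl(u-\vartheta(\eps x)\bigr)
\]
satisfies (H1), (H2) and (B). We claim that $n=1$ for all sufficiently small $\eps$.

Otherwise there are $\eps_j\to0$ and steady states $0<p^{(j)}<1$ with $\lambda_1(p^{(j)})\le0$. Each takes a value in $[\vartheta_0,1/2]$, since it would otherwise be strictly convex or strictly concave on $\R$. After translation we pass to a limit $0<p<1$ that solves $p''+p(1-p)(p-\bar\vartheta)=0$ for a constant $\bar\vartheta\in(0,1/2)$. All principal Dirichlet eigenvalues of the linearization at $p$ are nonpositive.

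But such a solution is the constant $\bar\vartheta$, or is periodic, or is homoclinic to $0$. The constant is linearly unstable, and so are the others, because $p'$ changes sign. This proves the claim.

Theorem~\ref{thm:bistable} now gives a unique, globally attracting random traveling wave. The periodic case is in \cite{DHZ17}. If $\vartheta_0$ is small and $\vartheta$ takes both extreme values, the quantitative hypothesis of \cite[Theorem~1.1(i)]{Zla17} fails.

\section{Further remarks}\label{sec:remarks}

Hypothesis (H2) excludes pinning and sub-ballistic motion, which we do not treat. When $n\ge2$, each step $U_k$ has a positive finite speed, but we have not proved that these speeds are ordered as in the periodic case. Outside case (B), the convergence of the Heaviside profile is obtained only in probability. Theorems~\ref{thm:terrace} and~\ref{thm:single} include monostable reactions with $f_u(x,0)=0$, but Theorem~\ref{thm:mono} does not.

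An almost periodic medium is covered by taking its hull as $\Omega$, and the conclusions then hold for almost every element of the hull. Our waves are measurable in the medium. We do not assert that they are continuous in it, or that they have bounded width. In particular, the wave with speed $\cmax$ need not be a transition front.

\end{document}
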